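# Learning arbitrary mixtures of $k$ Gaussians in time $(kd)^{O(k)}\,\mathrm{poly}(1/\varepsilon)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn any mixture of $k$ Gaussians in $\mathbb R^d$ to total variation distance $\varepsilon$ with $(kd)^{O(k)}\varepsilon^{-O(1)}$ samples and arithmetic operations. The covariances are unknown and may all differ. There is no assumption on separation, weights, norms or condition numbers. The best previous bounds that are polynomial in $d$ were doubly exponential in $k$. Our exponent of $d$ matches the statistical query lower bound up to a constant factor, and our exponent of $1/\varepsilon$ is an absolute constant. This answers a question of Chen, Kontonis and Shah. We also obtain proper learning and parameter recovery at cost $(kd/\varepsilon)^{O(k)}$.

## 1. Introduction

We observe independent samples from
$$p=\sum_{j=1}^k w_jG_j,\qquad G_j=N(\mu_j,\Sigma_j),\qquad \Sigma_j\succ0,$$
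on $\mathbb R^d$, where $k\ge2$ is known and components may coincide. The goal is to output $\hat p$ with $\mathrm{TV}(p,\hat p)\le\varepsilon$.

### Previous results

- Ashtiani et al. [1] showed that $\tilde\Theta(kd^2/\varepsilon^2)$ samples are necessary and sufficient. Their running time is exponential in $kd^2$.
- Moitra and Valiant [15] and Belkin and Sinha [3] proved polynomial learnability for fixed $k$. The introduction of [15] describes its exponent as linear in $k$. However, the full algorithm nests its accuracy parameters, and the later account in [2] gives its cost as $(d/\varepsilon)^{k^{\Omega(k)}}$.
- Bakshi et al. [2] obtained $d^{O(k)}\varepsilon^{-f(k)}$, even with outliers. This is the best general bound. As recorded in [6], $f(k)$ is of order $k^{k^2}$.
- Chen, Kontonis and Shah [6] obtained $d^{\mathrm{poly}(k\tau/\varepsilon)}$ for $\tau$-well-conditioned mixtures with weights at least $1/\mathrm{poly}(k)$.
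- Diakonikolas, Kane and Stewart [7] proved that statistical query algorithms have complexity $d^{\Omega(k)}$ when $d\ge\mathrm{poly}(k)$, even for constant $\varepsilon$.

Recent advances in efficient density estimation [8, 10] require a common spherical covariance. For the general problem, [6] asks: "What is the best possible runtime for learning general Gaussian mixture models with $k$ components? Can we improve over the doubly exponential runtime of moment-based methods?" It also asks whether its exponential dependence on $1/\varepsilon$ can be improved.

### New results

*Cost* means samples plus operations in the real-number model. Arithmetic, comparisons, square roots, $\exp$, $\log$, and uniform or normal random draws have unit cost. All implied constants are absolute, and $\varepsilon,\delta,w\in(0,1/2]$.

**Theorem 1 (density estimation).** There is an algorithm of cost $(kd)^{O(k)}\varepsilon^{-O(1)}$ that, with probability at least $0.9$, outputs a mixture $\hat p$ of $\mathrm{poly}(k/\varepsilon)$ Gaussians with $\mathrm{TV}(p,\hat p)\le\varepsilon$.

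In the regime of the lower bound [7], this cost is $d^{O(k)}\mathrm{poly}(1/\varepsilon)$. For $k=\log d$ and $\varepsilon=1/d$ it is quasi-polynomial, while the bounds above are at least exponential in a power of $d$.

The main step locates every component of non-negligible weight. Put $D=d+1$, $\bar x=(1,x)\in\mathbb R^D$, and $M(G)=\mathbb E_{X\sim G}\bar X\bar X^\top$. For $A,B\succ0$, define the metric
$$\Delta(A,B)=\min\{t\ge0:e^{-t}A\preceq B\preceq e^tA\}.$$
Then $\Delta(G,G')=\Delta(M(G),M(G'))$ is an affine-invariant metric on Gaussians.

**Theorem 2 (locating components).** There is an algorithm of cost $(kd/\delta)^{O(k)}w^{-O(1)}$ that outputs at most $k$ Gaussians. With probability at least $0.99$, every $G_j$ with $w_j\ge w$ is within $\Delta$-distance $\delta$ of an output, and every output is within $\Delta$-distance $\delta$ of some $G_i$.

**Theorem 3 (proper learning and parameters).** Each of the following can be done at cost $(kd/\varepsilon)^{O(k)}$, with probability at least $0.9$.

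(a) Output a mixture of at most $k$ Gaussians within total variation distance $\varepsilon$ of $p$.

(b) If all $w_j\ge\varepsilon$ and $\mathrm{TV}(G_i,G_j)\ge\varepsilon$ for $i\ne j$, output pairs $(\hat w_j,\hat G_j)$ with $|\hat w_j-w_j|\le\varepsilon$ and $\mathrm{TV}(\hat G_j,G_j)\le\varepsilon$, up to relabelling.

For fixed $k$, task (b) needs $\varepsilon^{-\Omega(k)}$ samples already when $d=1$ [11, 20].

### Method and credit

We follow the approach of Doss, Wu, Yang and Zhou [9], who determined minimax rates for mixtures with identity covariance and bounded means. They estimate the mixing measure as a whole, so no separation is needed. They control it through one-dimensional slices of its first $O(k)$ moment tensors. They return to higher dimension using a generic direction that nearly preserves all distances between atoms.

We carry this out for mixing measures on pairs (mean, covariance). Three additions make it efficient.

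1. A moment comparison inequality for unequal variances has exponent $O(k)$ in the resolution and is *almost linear in the weight* (Section 3). The univariate inequality of [15] is stated for separated mixtures, with one parameter governing both weights and separation.
2. We isolate components by multiplying the density by Gaussian windows. The product is again exactly a mixture of $k$ Gaussians, so accuracy requirements do not compound as the windows shrink (Sections 4 and 5).
3. For density estimation, it suffices to locate components to accuracy $c/d^2$, whatever $\varepsilon$ is. The rest is a convex problem (Section 6).

We also borrow zero counting under the heat flow from [12], fitting a valid measure to noisy moments from [20], and fitting by polynomial inequalities from [14]. Gaussian reweighting appears in [4], and gradual preconditioning in [13]. Decoding along lines through a random point comes from [18]. Lemma 10 uses Maurey's sampling argument.

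## 2. Conventions and tools

The letters $c,C$ denote positive absolute constants that may change between occurrences. We write $\phi_t$ for the $N(0,t)$ density and $\|\cdot\|$ for the operator norm of a matrix. Put $M_j=M(G_j)$, and call $j$ *heavy* if $w_j\ge w$.

For $S\succ0$ and symmetric $A$, let $\|A\|_S$ be the least $t$ with $-tS\preceq A\preceq tS$. Comparing $\|\cdot\|_S$ or $\Delta$ with a threshold takes two semidefiniteness tests. Clearly
$$\|A-B\|_B\le t\le\tfrac12\quad\Longrightarrow\quad\Delta(A,B)\le2t.\tag{1}$$
Suppose $\Delta(G,G')\le t\le1$. Choose affine coordinates with $G'=N(0,I)$ and $G=N(\mu,\Sigma)$. Then $\|M(G)-I\|\le2t$, so
$$|\mu|\le2t,\qquad\|\Sigma-I\|\le6t,\qquad\mathrm{TV}(G,G')\le C\sqrt d\,t.\tag{2}$$
The last bound follows from Pinsker's inequality.

To *thin* a list at scale $t$ is to take a maximal sublist with pairwise distances greater than $2t$. Each deleted element is within $2t$ of a retained one. If every element is within $t$ of one of $k$ fixed points, at most $k$ elements remain.

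Every subroutine uses fresh samples. On failure events, we truncate oversized lists and return the empty list for infeasible systems, so the cost bounds always hold.

We use four standard results.

**(T1)** [17] Feasibility of $m$ polynomial inequalities of degree at most $l$ in $n$ real variables can be decided in $(ml)^{O(n)}$ operations.

**(T2)** [5] If $q$ is a polynomial of degree at most $l$, $B\subset\mathbb R^D$ is a convex body, and $E\subset B$ has positive volume, then
$$\sup_B|q|\le(4D\operatorname{vol}B/\operatorname{vol}E)^l\sup_E|q|.$$

**(T3)** [19, Theorem 5.39] If $Z_1,\dots,Z_n$ are independent $N(0,I_d)$ vectors and $n\ge C(d+\log(1/\beta))$, then $\sum_i\bar Z_i\bar Z_i^\top\succeq I$ with probability at least $1-\beta$.

**(T4)** [16] On a compact convex set of diameter $B$, with convex losses whose gradients have norm at most $L$, averaged projected stochastic gradient descent has expected excess risk $O(BL/\sqrt n)$ after $n$ samples.

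## 3. Moment comparison with unequal variances

Give $\mathbb R^2$ the maximum norm, and let $\Theta=[-1,1]\times[0,1]$. For a signed measure $\Gamma=\sum_jc_j\delta_{(\mu_j,s_j)}$ on $\Theta$, put
$$m_r(\Gamma)=\sum_jc_j\,\mathbb E(\mu_j+\sqrt{s_j}Z)^r,\qquad Z\sim N(0,1).$$

**Proposition 4.** Let $\Gamma$ have at most $K$ atoms, with $\sum_j|c_j|\le2$, and let $\rho,w\in(0,1/2]$. Let $A$ be a set of its atoms at distance at least $\rho$ from all its other atoms. If $|\Gamma(A)|\ge w$, then
$$\max_{0\le r\le2K}|m_r(\Gamma)|\ \ge\ w\left(\frac{\rho}{K\log(e/w)}\right)^{C_0K}\tag{3}$$
for an absolute constant $C_0$.

The idea is that very small moments could be cancelled exactly without creating new sign changes. The next lemma shows that this is impossible.

Consider finite signed measures on $\mathbb R$ with all exponential moments. Let $\mathcal S_m$ consist of those $\nu$ for which $P\nu\ge0$ for some nonzero real polynomial $P$ of degree at most $m$ with only real roots.

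**Lemma 5.** Let $\nu\in\mathcal S_m$.

(a) $\nu+b\delta_y\in\mathcal S_{m+2}$ for all real $b,y$.

(b) $\phi_t*\nu\in\mathcal S_m$ for all $t>0$.

(c) If the moments of $\nu$ of orders $0,\dots,m$ vanish, then $\nu=0$.

*Proof.* (a) Use the polynomial $(x-y)^2P(x)$.

(b) We have $(\phi_t*\nu)(x)=\phi_t(x)H(x/t)$, where $H(z)=\int e^{zy-y^2/(2t)}\nu(dy)$. Since $P\nu\ge0$, the function $P(\partial_z)H$ is everywhere positive or identically zero.

Suppose $(\partial_z-y)h$ is identically zero or has at most $l$ real zeros. By Rolle's theorem applied to $e^{-yz}h$, the function $h$ is identically zero or has at most $l+1$ real zeros. Removing the linear factors of $P$ one at a time, we find that $H$ is identically zero or has at most $m$ real zeros. In the second case, take the product of the linear factors at the sign changes of $\phi_t*\nu$, with the appropriate overall sign.

(c) Since $\int P\,d\nu=0$ and $P\nu\ge0$, the measure $\nu$ is supported on the roots of $P$. Invertibility of the Vandermonde matrix gives $\nu=0$. ∎

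*Proof of Proposition 4.* We may assume there are exactly $K$ distinct atoms, all $c_j\ne0$, and $s_1\ge\dots\ge s_K$. Put $n=2K$, and let $\eta$ be the left side of (3). Define
$$u(x,\sigma)=\sum_{j:\,s_j>\sigma}c_j\,\phi_{s_j-\sigma}(x-\mu_j).$$

**Step 1: $u$ is large at a point away from the atoms.** For every $\chi\in C_c^\infty(\mathbb R^2)$,
$$\sum_jc_j\chi(\mu_j,s_j)=\iint u\,\big(\partial_\sigma-\tfrac12\partial_x^2\big)\chi\,dx\,d\sigma.\tag{4}$$
To see this, differentiate $\int\phi_{s_j-\sigma}(x-\mu_j)\chi(x,\sigma)\,dx$ in $\sigma$, use the heat equation, and integrate over $\sigma<s_j$.

Let $\chi$ be the indicator of the $\rho/2$-neighbourhood of $A$, convolved with a standard mollifier of radius $\rho/4$. Then $\chi=1$ within distance $\rho/4$ of $A$, and $\chi=0$ within distance $\rho/4$ of the other atoms. Its support lies in $[-2,2]\times[-1,2]$, and its first two derivatives are $O(\rho^{-2})$.

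The left side of (4) is $\Gamma(A)$. Hence this rectangle contains a point $(x_0,\sigma)$, at distance at least $\rho/4$ from every atom and with $\sigma\notin\{s_1,\dots,s_K\}$, such that
$$|u(x_0,\sigma)|\ge a:=cw\rho^2.$$
Fix this $\sigma$ and put $f=u(\cdot,\sigma)$.

**Step 2: $f$ is large on an interval.** Each term of $f$ has $t=s_j-\sigma\ge\rho/4$ or $|x_0-\mu_j|\ge\rho/4$. For complex $z$,
$$|\phi_t(z-\mu_j)|=(2\pi t)^{-1/2}\exp\left(-\frac{(\operatorname{Re}z-\mu_j)^2-(\operatorname{Im}z)^2}{2t}\right).$$
Let $|z-x_0|\le\rho/16$. In the first case this expression is $O(\rho^{-1/2})$. In the second it is at most $(2\pi t)^{-1/2}e^{-\rho^2/(64t)}=O(1/\rho)$. So $|f|\le C/\rho$ on this disc.

Let $I=[x_0-\rho/32,x_0+\rho/32]$. By Cauchy's estimates, a Taylor polynomial $T$ of degree at most $L=\lceil C\log(e/(w\rho))\rceil$ approximates $f$ within $a/8$ on $I$. Thus $\max_I|T|\ge7a/8$.

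Markov's inequality for polynomials gives $\max_I|T'|\le2L^2|I|^{-1}\max_I|T|$. Therefore $|T|\ge7a/16$ on an interval $J\subset I$ of length $h=\rho/(64L^2)$. In particular, $|f|\ge a/4$ on $J$.

**Step 3: a correction supported on $J$.** Put
$$F(z)=\sum_jc_je^{\mu_jz+s_jz^2/2}=\sum_{r\ge0}m_r(\Gamma)\frac{z^r}{r!},\qquad e^{-\sigma z^2/2}F(z)=\sum_{r\ge0}b_r\frac{z^r}{r!}.$$
Since $|\sigma|\le2$, comparison with the coefficients of $\eta e^{z+z^2}$ gives $|b_r|\le e^2n!\,\eta$ for $r\le n$.

Let $\mathcal B$ be the linear functional $x^r\mapsto b_r$. Let $P_i$ be the Legendre polynomial of degree $i$ rescaled to $J$, so $|P_i|\le1$ on $J$. Define
$$g=\mathbf 1_J\sum_{i=0}^n\frac{2i+1}{h}\,\mathcal B(P_i)\,P_i.$$
By orthogonality, $\int x^rg(x)\,dx=b_r$ for $r\le n$.

The three-term recurrence bounds the sum of the absolute coefficients of the standard Legendre polynomial by $3^i$. Since $J\subset[-3,3]$, the corresponding sum for $P_i$ is at most $(24/h)^i$. Hence
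$$\|g\|_\infty\le\eta\,(Cn/h)^{n+1}.\tag{5}$$

**Step 4: the correction cannot be small.** Suppose $\|g\|_\infty<a/4$. Let $l$ be the number of atoms with $s_j>\sigma$. We can build $f$ from the zero measure by alternately adding $c_j\delta_{\mu_j}$ and convolving with a Gaussian, in order of decreasing $s_j$. So $f\in\mathcal S_{2l}$ by Lemma 5. The function $f-g$ has the same sign as $f$ everywhere, so $f-g\in\mathcal S_{2l}$ too.

Continue the construction from $f-g$ with the remaining atoms. With $s_*=\min(\sigma,s_K)$, we obtain
$$\nu=N(0,\sigma-s_*)*(f-g)+\sum_{j>l}c_jN(\mu_j,s_j-s_*)\ \in\ \mathcal S_n,$$
where $N(\mu,0)=\delta_\mu$. Its Laplace transform is
$$e^{(\sigma-s_*)z^2/2}\left(e^{-\sigma z^2/2}F(z)-\int e^{zx}g(x)\,dx\right)=O(z^{n+1}).$$
So $\nu=0$ by Lemma 5(c). But if $l=K$, then $\nu=f-g$ is nonzero on $J$. If $l<K$, then $\nu$ has an atom of mass $c_K$ at $\mu_K$. Both cases are contradictions.

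Thus $\|g\|_\infty\ge a/4$, and (5) gives $\eta\ge(a/4)(h/(Cn))^{n+1}$. Since $L\le C\rho^{-1}\log(e/w)$ and $\rho\le1/2$, this implies (3). ∎

## 4. Locating components inside a window

Fix $S\succ0$, which we call a *window*. Choose $U$ with $UU^\top=DS$, and put $Y=U^{-1}\bar X$ for $X\sim p$. Then $Y\sim\sum_jw_jN(a_j,V_j)$ with $V_j\succeq0$. Completing the square in an eigenbasis of each $V_j$ gives
$$e^{-|y|^2/2}\sum_jw_jN(a_j,V_j)=\sum_j\tilde w_jN(\tilde a_j,\tilde V_j),$$
where
$$\tilde a_j=(I+V_j)^{-1}a_j,\qquad\tilde V_j=I-(I+V_j)^{-1},\qquad\tilde w_j=w_j\,\mathbb E_{G_j}e^{-|Y|^2/2}.\tag{6}$$

We record three facts. First, $w_j=\tilde w_j\int e^{|y|^2/2}\,dN(\tilde a_j,\tilde V_j)$. So Jensen's inequality gives, for every $j$,
$$\tilde w_j\le w_je^{-|\tilde a_j|^2/2},\qquad0\preceq\tilde V_j\preceq I.\tag{7}$$
Second, $M_j\preceq S$ implies $\mathbb E_{G_j}|Y|^2\le1$. Hence
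$$M_j\preceq S\quad\Longrightarrow\quad|\tilde a_j|\le1,\quad\tilde V_j\preceq I/2,\quad\tilde w_j\ge e^{-1/2}w_j.\tag{8}$$
Third, inverting (6) gives $M_j=U\Psi(\tilde a_j,\tilde V_j)U^\top$, where
$$\Psi(a,V)=(I-V)^{-1}aa^\top(I-V)^{-1}+(I-V)^{-1}-I.$$
The map $\Psi$ is $C$-Lipschitz on $\{|a|\le3,\ \|V\|\le3/4\}$.

Encode component $j$ by the quadratic polynomial
$$q_j(v)=\langle v,\tilde a_j\rangle+v^\top\tilde V_jv.$$
The *slice* of the reweighted mixing measure at $v$ is $\gamma_v=\sum_j\tilde w_j\delta_{q_j(v)}$. For $E\subset\mathbb R$, let $E^\xi=E+[-\xi,\xi]$.

**Lemma 6 (one slice).** Let $|v|\le1$ and $\xi,\omega,\beta\in(0,1/2]$. At cost $(k/\xi)^{O(k)}\mathrm{poly}(d,1/\omega,\log(1/\beta))$, one can compute a nonnegative measure $\hat\gamma_v$ with at most $k$ atoms such that, with probability at least $1-\beta$, every $E\subset\mathbb R$ satisfies
$$\gamma_v(E)\le\hat\gamma_v(E^\xi)+\omega,\qquad\hat\gamma_v(E)\le\gamma_v(E^\xi)+\omega.\tag{9}$$

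*Proof.* Put
$$R^2=C_1k\log\frac{k}{\xi\omega},\qquad\rho=\frac{\xi}{4kR^2},\qquad\omega'=\frac{\omega}{4k}.$$
Let $\eta$ be the right side of (3) with $K=2k$ and $w=\omega'$. Then $\log(1/\eta)=O(k\log(kR/(\xi\omega)))$. So a large enough constant $C_1$ ensures $R^2\ge4k$ and $2^{4k}e^{-R^2/2}\le\eta/8$. The inequality $(\log(e/\omega))^n\le n!\,e/\omega$, applied with $n=O(k)$, gives
$$1/\eta\le(k/\xi)^{O(k)}\omega^{-2}.\tag{10}$$

Define the measure on $\Theta$
$$\Gamma=\sum_{j:\,|\tilde a_j|\le R}\tilde w_j\,\delta_{(\langle v,\tilde a_j\rangle/R,\ v^\top\tilde V_jv/R^2)}.$$
For $r\le4k$, the statistic $e^{-|Y|^2/2}(\langle v,Y\rangle/R)^r$ lies in $[-1,1]$. Its mean is $m_r(\Gamma)$ plus the contribution of the components with $|\tilde a_j|>R$. By (7) and $\|Z\|_{L^r}\le\sqrt r\le R$, that contribution has absolute value at most
$$\sup_{t\ge R}e^{-t^2/2}(2t/R)^{4k}=2^{4k}e^{-R^2/2}\le\eta/8.$$
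By Hoeffding's inequality, $O(\eta^{-2}\log(k/\beta))$ samples give averages $\hat m_r$ with $|\hat m_r-m_r(\Gamma)|\le\eta/4$ for all $r\le4k$, with probability at least $1-\beta$.

We next fit a nonnegative measure on $\Theta$ with at most $k$ atoms and mass at most one. Requiring its moments to be within $\eta/4$ of the $\hat m_r$ gives $O(k)$ inequalities of degree $O(k)$ in $3k$ bounded variables. This system is feasible, since $\Gamma$ satisfies it. Bisect each coordinate, using (T1) to keep a feasible box, until all sides have length at most $\eta k^{-Ck}$. Let $\Gamma'$ be given by the lower corner of the box. It is nonnegative and has mass at most one. The moments are $k^{O(k)}$-Lipschitz in the parameters, so
$$|m_r(\Gamma-\Gamma')|<\eta\qquad(0\le r\le4k).$$

Join two atoms of $\Gamma+\Gamma'$ if their distance is less than $\rho$. There are at most $2k$ connected clusters, each of diameter at most $2k\rho$. By Proposition 4, every cluster $A$ satisfies $|\Gamma(A)-\Gamma'(A)|<\omega'$.

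Let $\hat\gamma_v$ be the image of $\Gamma'$ under $(\mu,s)\mapsto R\mu+R^2s$. The image of each cluster has diameter at most $\xi$. The image of $\Gamma$ is $\gamma_v$ with mass at most $e^{-R^2/2}\le\omega/2$ removed. Summing over the clusters whose images meet $E$ proves (9). The cost follows from (10) and (T1). ∎

We now match atoms across slices. The matching must lose only a polynomial factor in accuracy, since that factor is raised to the power $O(k)$ in the cost.

**Lemma 7 (Locate).** There is a procedure $\mathrm{Locate}(S,\delta)$ of cost $(kd/\delta)^{O(k)}\mathrm{poly}(1/w,\log(1/\beta))$ that outputs at most $k$ symmetric matrices. With probability at least $1-\beta$:

(a) every heavy $j$ with $M_j\preceq S$ has an output $\hat M$ with $\|\hat M-M_j\|_S\le\delta$;

(b) every output $\hat M$ satisfies $\|\hat M-M_i\|_S\le\delta$ for some $i$.

*Proof.* Call $j$ a *target* if it is heavy and $M_j\preceq S$. Let $\xi$ be a parameter chosen below. At each point $v$ that we need, apply Lemma 6 once with $\omega=w/(4k)$. Let $\mathcal Y(v)$ be the set of atoms of $\hat\gamma_v$ of mass greater than $\omega$. A target has $\tilde w_j>(k+1)\omega$ by (8). So (9) gives:

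- for every target $j$, the value $q_j(v)$ is within $\xi$ of $\mathcal Y(v)$;
- every element of $\mathcal Y(v)$ is within $\xi$ of some $q_i(v)$.

We use $O(kD^2)$ points, and arrange that all these calls succeed with probability at least $0.99$.

**A generic point.** Write $\|q\|=\sup_{|v|\le1}|q(v)|$, and draw $v_0$ uniformly from the unit ball. By (T2), every nonzero quadratic $q$ satisfies
$$\Pr\big(|q(v_0)|\le t\|q\|\big)\le4D\sqrt t.\tag{11}$$
Put $H=(200Dk^2)^2$. With probability at least $0.99$,
$$\|q_i-q_j\|\le H\,|q_i(v_0)-q_j(v_0)|\quad\text{for all }i,j.\tag{12}$$

**Decoding along a line.** Fix $y_0\in\mathcal Y(v_0)$, and let $j$ be any index with $|q_j(v_0)-y_0|\le\xi$. Let $v$ be one of the *nodes* $\pm e_b/2$ or $(e_b+e_{b'})/2$ with $b<b'$. Put $v(t)=(1-t)v_0+tv$.

Try all pairs $y_{1/2}\in\mathcal Y(v(1/2))$ and $y_1\in\mathcal Y(v)$. Let $P$ be the quadratic with values $y_0,y_{1/2},y_1$ at $0,1/2,1$. Accept the pair if $P(t)$ is within $3\xi$ of $\mathcal Y(v(t))$ for all $t\in\{0,\frac1{2k},\dots,1\}$.

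If $j$ is a target, some pair is accepted. Indeed, choose values within $\xi$ of those of $q_j$. Interpolation at three equally spaced points increases the error by a factor of at most $5/4$.

Conversely, consider any accepted pair. At each of the $2k+1$ test points, $P(t)$ is within $4\xi$ of some $q_i(v(t))$. One index $i$ occurs at three of these points. Lagrange interpolation at those three points gives
$$|P(t)-q_i(v(t))|\le3(2k)^2\cdot4\xi=48k^2\xi\qquad(0\le t\le1).$$
Taking $t=0$ gives $|q_i(v_0)-q_j(v_0)|\le49k^2\xi$. Taking $t=1$ and using (12) then gives
$$|y_1-q_j(v)|\le97Hk^2\xi.$$

**Assembling a matrix.** Discard $y_0$ if some node has no accepted pair. Otherwise choose an accepted value $y_1$ at each node. These values determine a unique polynomial $\langle v,\hat a\rangle+v^\top\hat Vv$ with $\hat V$ symmetric. Each entry of $\hat a$ and $\hat V$ is a combination of at most three of the values, with bounded coefficients. Therefore
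$$|\hat a-\tilde a_j|+\|\hat V-\tilde V_j\|\le CDHk^2\xi.$$

Take $\xi=c\delta/(D^2Hk^2)$. Discard $y_0$ unless $|\hat a|\le2$ and $\|\hat V\|\le2/3$. By (8), it is not discarded if $j$ is a target. If it survives, both $(\hat a,\hat V)$ and $(\tilde a_j,\tilde V_j)$ lie in the region where $\Psi$ is Lipschitz. Output $\hat M=U\Psi(\hat a,\hat V)U^\top$. Since $UU^\top=DS$, a small enough $c$ gives $\|\hat M-M_j\|_S\le\delta/7$.

So with probability at least $0.98$, one run is *good*, meaning that (a) and (b) hold with $\delta/7$ in place of $\delta$.

**Amplification.** Perform $O(\log(1/\beta))$ independent runs. With probability at least $1-\beta$, more than half are good. Keep a matrix if more than half of the runs contain a matrix within $2\delta/7$ of it in $\|\cdot\|_S$. Each kept matrix is then within $3\delta/7$ of some $M_i$. The estimate of a target in any good run is kept. Thinning at scale $3\delta/7$ completes the proof. ∎

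## 5. Finding the windows

Locate has error small relative to $S$. We therefore need, for each heavy $j$, a window within a constant factor of $M_j$. The next lemma shrinks the excess in a window by $2^T$ at cost polynomial in $T$.

**Lemma 8 (Zoom).** There is a procedure $\mathrm{Zoom}(S,T)$ of cost $(kd)^{O(k)}\mathrm{poly}(T,1/w,\log(1/\beta))$ that outputs at most $k$ positive definite matrices. With probability at least $1-\beta$, every heavy $j$ with $M_j\preceq S$ has an output $W$ with
$$M_j\preceq W\preceq8(M_j+2^{-T}S).$$

*Proof.* Put $A_{i,t}=M_i+2^{-t}S$. We maintain a list $\mathcal L_t$ of at most $k$ positive definite matrices. The invariant is that each heavy $j$ with $M_j\preceq S$ has some $B\in\mathcal L_t$ with $\Delta(B,A_{j,t})\le1$. It holds for $\mathcal L_0=\{S\}$.

For each $B\in\mathcal L_t$, run $\mathrm{Locate}(3B,10^{-3})$ with failure probability $\beta/(kT)$. For each output $\hat M$, form $B'=\hat M+2^{-t-1}S$, and keep it if $B'\succeq B/8$.

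By Lemma 7(b), a kept matrix satisfies $\|B'-A_{i,t+1}\|_{B'}\le0.024$ for some $i$. Hence $\Delta(B',A_{i,t+1})\le0.05$ by (1).

Now let $B$ be the matrix that serves $j$ in the invariant. Then $M_j\preceq3B$, so Lemma 7(a) supplies an estimate of $M_j$. The resulting matrix is kept, because
$$B'\succeq A_{j,t+1}-0.003B\succeq\left(\tfrac1{2e}-0.003\right)B\succeq B/8.$$
It is within $\Delta$-distance $0.05$ of $A_{j,t+1}$.

Thin all kept matrices at scale $0.05$ in $\Delta$ to obtain $\mathcal L_{t+1}$. At most $k$ remain, and the invariant holds with distance $0.15$. Finally, output $\{eB:B\in\mathcal L_T\}$ and use $e^2<8$. ∎

Zoom alone would give a cost that depends on the logarithm of a condition number. The following step removes that dependence by jumping over scales at which no component lies. We allow the formal window $W=\infty$, for which $W^{-1}=0$ and every matrix is $\preceq W$.

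**Lemma 9 (Refit).** There are a number $\Lambda=\mathrm{poly}(k,d,1/w,1/\beta)$, with $\Lambda\ge1$, and a procedure $\mathrm{Refit}(W)$ of cost $\mathrm{poly}(k,d,1/w,\log(1/\beta))$ that outputs a matrix $S\succeq0$. With probability at least $1-\beta$, every heavy $j$ with $M_j\preceq W$ satisfies
$$M_j\preceq S,\qquad\|S\|_{M_j}\le\Lambda\max\{\|M_i\|_{M_j}:M_i\preceq\Lambda W\}.$$

*Proof.* Put
$$n=\lceil C(d+\log(k/\beta))/w\rceil,\qquad\lambda=3nD/\beta,\qquad\Lambda=C\lambda(n/\beta)^2.$$
Draw $n$ samples and keep those with $\bar x^\top W^{-1}\bar x\le\lambda$. Let $S$ be the sum of $\bar x\bar x^\top$ over the kept samples. Each of the following events has probability at least $1-\beta/3$.

1. *Every sample satisfies $\bar x^\top M_i^{-1}\bar x\le\lambda$, where $i$ is its component.* This quantity has mean $D$, so Markov's inequality and a union bound apply.

2. *For every heavy $j$, the sum of $\bar x\bar x^\top$ over the samples from $G_j$ is $\succeq M_j$.* Apply a Chernoff bound to the number of such samples, and then (T3) in coordinates where $G_j$ is standard.

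3. *No sample from a component with $M_i\not\preceq\Lambda W$ is kept.* For such $i$, choose $v$ with $v^\top Wv=1$ and $v^\top M_iv>\Lambda$. A kept sample has $\langle v,\bar x\rangle^2\le\lambda$. Any real Gaussian $Q$ with $\mathbb EQ^2=1$ satisfies $\Pr(|Q|\le t)\le Ct$. Indeed, its variance or its squared mean is at least $1/2$, so its density on $[-1/4,1/4]$ is bounded by a constant. Thus event 3 fails with probability at most $Cn\sqrt{\lambda/\Lambda}\le\beta/3$.

Suppose all three events hold. If $M_j\preceq W$, event 1 shows that all samples from $G_j$ are kept. For heavy $j$, event 2 then gives $M_j\preceq S$. By events 1 and 3, each kept sample satisfies $\bar x\bar x^\top\preceq\lambda M_i$ for some $i$ with $M_i\preceq\Lambda W$. Since $n\lambda\le\Lambda$, the second claim follows. ∎

*Proof of Theorem 2.* Give every call to Refit and Zoom, and every final call to Locate, failure probability $\beta=k^{-k}/300$. Put
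$$T=\lceil\log_2(16\Lambda^2)\rceil=O(k\log k+\log(d/w)).$$
Starting from $\mathcal W_0=\{\infty\}$, compute
$$\mathcal W_{r+1}=\bigcup_{W\in\mathcal W_r}\mathrm{Zoom}(\mathrm{Refit}(W),T)\qquad(0\le r<k),$$
skipping singular outputs of Refit. Then $|\mathcal W_r|\le k^r$. Including the final step below, there are at most $3k^k$ calls. So all succeed with probability at least $0.99$, and the total cost is as claimed.

Fix a heavy $j$, and put $\kappa_i=\|M_i\|_{M_j}$. By Lemmas 8 and 9, we can follow a chain $W_r\in\mathcal W_r$ with $M_j\preceq W_r$, taking at each step the output of Zoom that serves $j$. Define
$$\ell_r=\max\{\kappa_i:M_i\preceq\Lambda W_r\}.$$
The two lemmas give
$$\|W_{r+1}\|_{M_j}\le8(1+2^{-T}\Lambda\ell_r)\le8+\frac{\ell_r}{2\Lambda},\qquad\ell_{r+1}\le\Lambda\|W_{r+1}\|_{M_j}\le8\Lambda+\frac{\ell_r}2.$$
So $\ell_r$ strictly decreases while it exceeds $16\Lambda$, and stays at most $16\Lambda$ afterwards. It takes values in $\{\kappa_1,\dots,\kappa_k\}$, and $\kappa_j=1$. Hence $\ell_{k-1}\le16\Lambda$, and
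$$M_j\preceq W_k\preceq16M_j.$$

Finally, run $\mathrm{Locate}(W,\delta/400)$ for each $W\in\mathcal W_k$, and keep the outputs with $\hat M\succeq W/32$. By (1), each kept matrix is within $\Delta$-distance $0.16\delta$ of some $M_i$. For a heavy $j$, the estimate from the window $W_k$ above is kept, since $1/16-1/400>1/32$.

Thin at scale $0.16\delta$. At most $k$ matrices remain, and each heavy $M_j$ is within $0.48\delta$ of one of them. Divide each matrix by its top-left entry. Since every $M_i$ has top-left entry one, this at most doubles these distances. A positive definite matrix with top-left entry one equals $M(\hat G)$ for a unique Gaussian $\hat G$. Output these Gaussians. ∎

## 6. From components to densities

A rough estimate of a Gaussian yields a small random family whose convex hull approximates that Gaussian to any desired accuracy.

**Lemma 10.** Given a Gaussian $\hat G$ and an integer $m$, one can draw $m$ random Gaussians at cost $\mathrm{poly}(m,d)$ with the following property. For every Gaussian $G$ with $\Delta(G,\hat G)\le c_0/d^2$, the expected total variation distance from $G$ to their convex hull is at most $C/\sqrt m$. Here $c_0=10^{-3}$.

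*Proof.* Use coordinates with $\hat G=N(0,I)$, of density $\varphi$, and $G=N(\mu,\Sigma)$. Put $\tau=1/(8d)$ and $g_z=N(z,(1-\tau)I)$. Draw $z_1,\dots,z_m$ independently from $\pi=N(0,\tau I)$, and output $g_{z_1},\dots,g_{z_m}$.

By (2), $\Sigma-(1-\tau)I=\tau(I+E)$ with $\|E\|\le48c_0/d$. Also $b=\mu/\sqrt\tau$ has $|b|\le6c_0$. Let $r$ be the density of $N(\mu,\tau(I+E))$ with respect to $\pi$. Then $G=\mathbb E_\pi[r(z)g_z]$.

Work in an eigenbasis of $E$, with eigenvalues $\zeta_i$. Direct Gaussian integration gives
$$\mathbb E_\pi r^4=\prod_{i=1}^d(1+\zeta_i)^{-3/2}(1-3\zeta_i)^{-1/2}\exp\left(\frac{6b_i^2}{1-3\zeta_i}\right)\le C,$$
$$\int\frac{g_z^2}{\varphi}=(1-\tau^2)^{-d/2}e^{|z|^2/(1+\tau)}\le Ce^{|z|^2},\qquad\mathbb E_\pi e^{2|z|^2}=(1-4\tau)^{-d/2}\le C.$$
Put $\tilde g=m^{-1}\sum_ir(z_i)g_{z_i}$. By independence and the Cauchy–Schwarz inequality,
$$\mathbb E\|\tilde g-G\|_1^2\le\mathbb E\int\frac{(\tilde g-G)^2}{\varphi}\le\frac1m\,\mathbb E_\pi\left[r(z)^2\int\frac{g_z^2}{\varphi}\right]\le\frac Cm.$$
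Normalizing $\tilde g$ to have mass one puts it in the convex hull and at most doubles its $L^1$ error. ∎

**Lemma 11.** Let $g_1,\dots,g_m$ be known Gaussians, and let $\alpha\in(0,1/2]$. Suppose their convex hull contains a density within total variation distance $\alpha$ of $p$. At cost $\mathrm{poly}(m,d,1/\alpha)$, one can find $\hat p$ in the hull with
$$\mathbb E\,\mathrm{TV}(p,\hat p)\le C\sqrt{\alpha\log(m/\alpha)}.$$

*Proof.* Write $g_\lambda=\sum_i\lambda_ig_i$. Let $\Omega$ be the set of probability vectors with all $\lambda_i\ge\alpha/m$. Some $\lambda^*\in\Omega$ has $\mathrm{TV}(p,g_{\lambda^*})\le2\alpha$. On $\Omega$, the loss
$$\ell(\lambda,x)=\log\frac{\sum_ig_i(x)}{g_\lambda(x)}$$
is convex in $\lambda$, takes values in $[0,\log(m/\alpha)]$, and has gradient norm at most $m^{3/2}/\alpha$. Projection onto $\Omega$ takes polynomial time. By (T4), polynomially many samples give $\hat\lambda$ with expected excess risk at most $\alpha$ under $p$.

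Now $\ell(\hat\lambda,\cdot)-\ell(\lambda^*,\cdot)=\log(g_{\lambda^*}/g_{\hat\lambda})$. Its integrals against $p$ and against $g_{\lambda^*}$ differ by at most $4\alpha\log(m/\alpha)$. Therefore
$$\mathbb E\,\mathrm{KL}(g_{\lambda^*}\|g_{\hat\lambda})\le\alpha+4\alpha\log(m/\alpha).$$
Take $\hat p=g_{\hat\lambda}$, and apply Pinsker's inequality and the triangle inequality. ∎

*Proof of Theorem 1.* Put $\alpha=c\varepsilon^3/k$. Apply Theorem 2 with $w=\alpha/(2k)$ and $\delta=c_0/d^2$. This costs $(kd)^{O(k)}\varepsilon^{-O(1)}$, because $\delta$ does not depend on $\varepsilon$.

Apply Lemma 10 to each output with $m=\lceil C/\alpha^2\rceil$, and let $\mathcal H$ be the convex hull of all the resulting Gaussians. By Markov's inequality, with probability at least $0.99$,
$$\sum_{j\text{ heavy}}w_j\,\mathrm{TV}(G_j,\mathcal H)\le\alpha/2.$$
The other components have total weight at most $\alpha/2$. So $\mathrm{TV}(p,\mathcal H)\le\alpha$ by convexity.

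Lemma 11 now gives expected error at most $C\sqrt{\alpha\log(km/\alpha)}\le C\alpha^{1/3}$. This is at most $\varepsilon/100$ when $c$ is small. Markov's inequality completes the proof. The output has at most $km=O(k^3/\varepsilon^6)$ components. ∎

*Proof of Theorem 3.* (a) Use the same $\alpha$ and $w$, but take $\delta=c\alpha/\sqrt d$ in Theorem 2. By (2), $p$ is within total variation distance $\alpha$ of the convex hull of the at most $k$ outputs. Apply Lemma 11 to them.

(b) Apply Theorem 2 with $w=\varepsilon$ and $\delta=(\varepsilon/(kd))^{C_2}$, for a large constant $C_2$. By (2) and the separation, the outputs correspond bijectively to the components, with $\mathrm{TV}(\hat G_j,G_j)\le\varepsilon/10$. It remains to estimate the weights.

Fix $j$, and use the notation of Section 4 with $S=2M(\hat G_j)$. Then $M_j\preceq S\preceq3M_j$. For $i\ne j$, (1) and (2) give $\|M_i-M_j\|_S\ge c\varepsilon/\sqrt d$.

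Taking odd and even parts shows that $\|q_i-q_j\|$ bounds both $|\tilde a_i-\tilde a_j|$ and $\|\tilde V_i-\tilde V_j\|$. So by (8), either $\|q_i-q_j\|\ge1/4$ or the Lipschitz bound for $\Psi$ applies. In both cases $\|q_i-q_j\|\ge c\varepsilon/D^2$. Draw $v_0$ uniformly from the unit ball. By (11), with probability at least $1-0.01/k$,
$$|q_i(v_0)-q_j(v_0)|\ge b:=c\varepsilon/(kD)^4\qquad\text{for all }i\ne j.$$

Compute $\hat q_j$ and $\hat t_j=\mathbb E_{\hat G_j}e^{-|Y|^2/2}$ in closed form from $\hat G_j$. By (2) and (6), $\|\hat q_j-q_j\|\le C\delta\le b/4$. Also $|\hat t_j-\tilde w_j/w_j|\le\varepsilon/10$, and $\hat t_j\ge1/2$.

Apply Lemma 6 at $v_0$ with $\xi=b/8$, $\omega=\varepsilon/10$ and $\beta=0.01/k$. Let $I$ be the interval of radius $b/2$ around $\hat q_j(v_0)$. It contains the $\xi$-neighbourhood of $q_j(v_0)$, and $I^\xi$ contains no other $q_i(v_0)$. So (9) gives $|\hat\gamma_{v_0}(I)-\tilde w_j|\le\varepsilon/10$. Thus $\hat w_j=\hat\gamma_{v_0}(I)/\hat t_j$ is within $\varepsilon$ of $w_j$. A union bound over $j$ completes the proof. ∎

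## 7. Scope

The bounds count real arithmetic operations, and we have not optimized the constants in the exponents. The matching lower bound [7] applies to statistical query algorithms. Unlike [2], we do not treat outliers. The output in Theorem 1 may have more than $k$ components. Whether the same cost can be achieved with exactly $k$ components remains open.
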